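# Full faithfulness of the categorical local Langlands functors for $GL_n$ modulo $\ell$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two adjoint functors which Fargues and Scholze construct between sheaves on the stack of rank $n$ bundles on the Fargues–Fontaine curve and sheaves on the stack of Langlands parameters. With coefficients in $\overline{\mathbb F}_\ell$, for every $n$ and every $\ell\neq p$, we prove that one is fully faithful and that the other is fully faithful on compact objects. This expresses the mod $\ell$ cohomology of the Lubin–Tate tower on the stack of parameters, and attaches a nonzero Hecke eigensheaf to every mod $\ell$ representation of the Weil group.

## Introduction

Fix a $p$-adic field $K$, an integer $n\geq 1$ and a prime $\ell\neq p$, and put $\Lambda=\overline{\mathbb F}_\ell$. The smooth $\Lambda$-representations of $GL_n(K)$ and of its inner forms all lie in the category $\mathcal D=D_{\text{ét}}(\mathrm{Bun}_n,\Lambda)$. The cohomology of the Lubin–Tate tower is a stalk of a Hecke operator on $\mathcal D$. In [FS], perfect complexes on the stack $X$ of $n$-dimensional representations of $W_K$ are made to act on $\mathcal D$. Acting on the Whittaker sheaf $\mathcal W$ gives a functor $a$, with a right adjoint $c$:
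$$a:\mathrm{IndPerf}(X)\rightleftarrows\mathcal D:c .$$
The conjecture of Fargues and Scholze predicts that $c$ identifies the compact objects of $\mathcal D$ with the coherent complexes on $X$ having quasi-compact support and nilpotent singular support, and that it sends $\mathcal W$ to $\mathcal O_X$. We prove both full faithfulness statements contained in this prediction, cf. Theorems 4.2.1 and 5.2.1.

**Theorem.** *For all $n$, $K$ and $\ell\neq p$:*

*(i) if $A,B\in\mathcal D$ are compact, then $\mathrm{RHom}(A,B)\to\mathrm{RHom}(cA,cB)$ is an isomorphism;*

*(ii) the functor $a$ is fully faithful, that is, $c(\mathcal W)=\mathcal O_X$.*

Three consequences are drawn in §5.3. The mod $\ell$ cohomology complex of the Lubin–Tate tower, and of any basic local Shimura variety for $GL_n$, is a complex of homomorphisms on $X$. Every $\rho:W_K\to GL_n(\Lambda)$, semisimple or not, is the eigenvalue of a Hecke eigensheaf with one-dimensional Whittaker coefficient. With integral coefficients, the Whittaker coefficients of the tilting Hecke translates of $\mathcal W$ have no torsion.

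The proof is a geometric Rankin–Selberg method. In §3 we write $ac$ as a colimit of explicit integral operators $Z_N$; this rests on the exponential sums computed in §2. Fourier inversion along the mirabolic subgroup shows that $Z_N$ differs from the identity by Eisenstein series, cf. Proposition 3.1.1. The main observation is that, tested against a compact object, only finitely many of these error terms survive, and their cohomological degree tends to infinity with $N$. This gives (i). For (ii) all error terms contribute, and we control them by a square-root cancellation estimate, cf. Proposition 2.3.1.

The motivation comes from non-abelian Lubin–Tate theory with torsion coefficients. Boyer described in [Bo1] the lattices in elliptic representations relevant to the Lubin–Tate tower, and proved in [Bo2] that its cohomology is free. Dat determined the supercuspidal part integrally in [Da]. A spectral formula for the whole complex was conjectured by Zhu [Zh]. For $\overline{\mathbb Q}_\ell$-coefficients, Hansen and Mann [HM] prove the full conjecture for $GL_n$, assuming that $c$ is compatible with Eisenstein series. Modulo $\ell$, the results known to me concern tori [Zo1] and parameters whose constituents are in general position [Zo2], [Ng]. On global functions, (ii) is the mod $\ell$ form of the theorem of Helm and Moss [HMo].

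Several ideas are borrowed from the classical geometric Langlands program. The iterated Fourier transform is that of Drinfeld and Laumon, cf. [FGV]. Its use for Rankin–Selberg integrals is due to Lysenko [Ly], and its use for full faithfulness to Gaitsgory and Beraldo [Be]. The algebra $c(\mathcal W)$ is the analogue of the one studied in [GR]. Averaging functors and Fourier transforms on the Fargues–Fontaine curve were introduced in [AL1], [AL2].

The essential image of $c$ is not determined here. In particular I do not prove that $cA$ is coherent for compact $A$.

## 1. Recollections on $\mathrm{Bun}_n$ and the spectral action

We fix a nontrivial character $\psi:K\to\Lambda^\times$ and a square root in $\Lambda$ of the residue cardinality $q$. We write $\hat G=GL_{n,\Lambda}$, and $\mathrm{Hom}$ for complexes of homomorphisms.

### 1.1. Eisenstein series and constant terms

We use the six operations on v-stacks of [GHW]. All the sheaves below are overconvergent, so isomorphisms and bounds on degrees can be checked at geometric points of rank one.

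By [FS, V.4, IX.2], compact objects of $\mathcal D$ are supported on finitely many strata, the $\mathrm{Hom}$ between two of them is bounded, and the Hecke operators $T_V$ preserve them. The Satake sheaf defining $T_V$ is denoted $\mathcal S_V$. We write $A(N)$ for the transport of $A$ by $\mathcal E\mapsto\mathcal E(N)$. A *twist* is a tensor product with powers of $|\det|$.

For $0<k<n$ let $M=GL_k\times GL_{n-k}$. The stack of exact sequences of bundles $0\to\mathcal B\to\mathcal E\to\mathcal G\to0$ with $\mathcal B$ of rank $k$ maps by $\mathfrak p$ to $\mathrm{Bun}_n$ and by $\mathfrak q$ to $\mathrm{Bun}_M$. Put $\mathrm{Eis}=\mathfrak p_!\mathfrak q^*$ and $\mathrm{CT}=\mathfrak q_!\mathfrak p^*$, and let $\mathrm{CT}^m$ be the component where $\deg\mathcal B=m$.

**1.1.1. Theorem** ([HI], [HHS, Theorem 1.2.1]). *The dualizing complex of $\mathfrak q$ is a shift of the modulus character. Each $\mathrm{CT}^m$ preserves compact objects. On each component, the right adjoint of $\mathrm{Eis}$ is, up to shift and twist, the constant term for the opposite parabolic.*

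*Remark:* let $V$ be a tensor product of minuscule representations. Stratify each modification by its position relative to $\mathcal B$. This writes $T_V\mathrm{Eis}$ as a finite extension of functors $\mathrm{Eis}\,T_{V'}[r]$, where $V'$ is a tensor product of minuscule representations of $\hat M$. The pairs $(V',r)$ do not depend on the component.

### 1.2. Banach–Colmez spaces

Let $\mathcal F=\mathcal E/\mathcal A$ be a flat family of coherent sheaves over a base $S$. Assume that $\mathcal F$ is torsion, or that $\mathcal E$ has positive slopes and $\mathcal A$ is semistable of slope $0$. We use the following facts from [FS, II.3, V.2] and [AL2].

- The map $f:H^0(\mathcal F)\to S$ is cohomologically smooth of dimension $\deg\mathcal F$. Its dualizing complex comes from an invertible object $\omega_{\mathcal F}$ on $S$, and $f_!\Lambda=\omega_{\mathcal F}^{-1}$.
- In the second case, a Haar measure on $H^0(\mathcal A)$ identifies $\omega_{\mathcal F}$ with $\omega_{\mathcal E}$.
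- There is no nonzero map $\mathcal F\to\mathcal O$, and $\mathrm{Ext}^1(\mathcal F,\mathcal O)$ is separated over $S$.

The stack of extensions of $\mathcal O$ by $\mathcal O$ is $[*/K]$, on which $\psi$ defines a rank one sheaf $e$. We write $e(g)$ for its pullback by a map $g$. An extension $\xi$ of $\mathcal F$ by $\mathcal O$ and a section $s$ of $\mathcal F$ give a point $\xi(s)$ of $[*/K]$.

**1.2.1. Lemma.** *The complex $f_!\,e(\xi(s))$ is the restriction of $\omega_{\mathcal F}^{-1}$ to the closed locus $\xi=0$, extended by zero.*

*Proof.* At a geometric point where $\xi\neq0$, the middle term $\mathcal F'$ of the extension has positive slopes. The connected group $H^0(\mathcal F')$ acts trivially on its own cohomology. Hence the $(K,\psi)$-coinvariants of $R\Gamma_c(H^0(\mathcal F'))$, which form the stalk in question, vanish. ∎

### 1.3. The spectral action

The stack $X$ is an increasing union of open and closed substacks $X_P=[\mathrm{Spec}\,R_P/\hat G]$, indexed by open subgroups $P$ of wild inertia, normal in $W_K$. Here $X_P$ is the stack of representations of a dense discrete subgroup $\Pi\subset W_K/P$, an extension of $\mathbb Z[1/p]\rtimes\mathbb Z$ by a finite $p$-group. Perfect complexes are understood to have quasi-compact support.

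**1.3.1. Theorem** ([FS, VIII.5, IX.5, X.0.1, X.3]).

*(i) The $\hat G$-module $R_P$ has a good filtration, and representations of $\hat G$ generate $\mathrm{Perf}(X_P)$.*

*(ii) As a presentably symmetric monoidal category, $\mathrm{IndPerf}(X_P)$ is the colimit of $\mathrm{IndPerf}(B\hat G)$ over the space $B\Pi$.*

*(iii) This category acts on a direct factor $\mathcal D_P$ of $\mathcal D$, and every compact object lies in some $\mathcal D_P$. For a representation $V$ of $\hat G^J$, the associated $\Pi^J$-equivariant bundle acts by $T_V$, functorially in the finite set $J$.*

The action is denoted $*$. It is compatible with products of groups. By Drinfeld's lemma [FS, IX.1], and because $W_K$ and $\Pi$ have the same cohomology on smooth $\Lambda[W_K/P]$-modules, for compact $A\in\mathcal D_P$ we have
$$R\Gamma((\mathrm{Div}^1)^J,T_VA)=R\Gamma(\Pi^J,V*A).\tag{1.3.2}$$

### 1.4. The Whittaker sheaf

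Let $\mathrm{Bun}_{U_k}=[*/U_k(K)]$ classify bundles $\mathcal A$ with a flag $\mathcal A_1\subset\dots\subset\mathcal A_k=\mathcal A$ whose graded pieces are trivialized. Let $\mathcal L_\psi$ be the product of the sheaves $e(\mathcal A_{i+1}/\mathcal A_{i-1})$. For $k=n$, its $!$-pushforward to $\mathrm{Bun}_n$ is $\mathcal W$. Replacing $\psi$ by $\psi^{-1}$ gives $\mathcal W^-$. Put
$$\mathrm{coeff}(A)=R\Gamma_c(\mathrm{Bun}_n,A\otimes\mathcal W^-).$$

The component $\mathcal W_P$ involves finitely many blocks, by [FS, IX.7.4]. By [He, §§2, 3, 5]:

- $\mathcal W_P$ is compact, and $\mathrm{coeff}=\mathrm{Hom}(\mathcal W_P,-)$ on $\mathcal D_P$;
- the ring $\mathfrak Z=\mathrm{End}(\mathcal W_P)$ is noetherian;
- each $H^i\mathrm{coeff}(A)$ is a finite $\mathfrak Z$-module when $A$ is compact.

Thus $a(\mathcal F)=\mathcal F*\mathcal W$ preserves compact objects. Its right adjoint $c$ is continuous and $\mathrm{Perf}(X)$-linear. The monad $ca$ is the tensor product with the algebra $\mathfrak E=c(\mathcal W)$.

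## 2. Exponential sums over spaces of lattices

Fix a geometric point $D=\sum d_x\,x$ of $\mathrm{Div}^d$. The local objects below are products over the points of $D$, so we treat $D=d\,x$. In general a weight $\lambda$ is a family $(\lambda_x)$, and the Künneth formula applies.

### 2.1. The Casselman–Shalika formula modulo $\ell$

Let $\mathfrak o$ be the completed local ring at $x$, with uniformizer $t$ and fraction field $\mathfrak k$. The boundary map $\mathfrak k/\mathfrak o\to[*/K]$ pulls $e$ back to $\mathfrak k/\mathfrak o$. For a torsion module $Q$ put $Q^\vee=\mathrm{Hom}_{\mathfrak o}(Q,\mathfrak k/\mathfrak o)=\mathrm{Ext}^1(Q,\mathcal O)$.

For $\lambda\in\mathbb N^n$ of sum $d$, let $\mathbb A_\lambda$ be the space of lattices $L\subset\mathfrak o^n$ spanned by the columns of an upper triangular matrix with diagonal $(t^{\lambda_i})$. Put $Q_k=\mathfrak o^k/(L\cap\mathfrak o^k)$, and let $\xi_k\in Q_k^\vee$ be the last coordinate divided by $t^{\lambda_k}$. We abbreviate $(Q_n,\xi_n)$ to $(Q,\xi)$.

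Column $k+1$ is determined by an arbitrary element $v_k\in Q_k$. So $\mathbb A_\lambda$ has dimension $h_\lambda=\sum(n-i)\lambda_i$. It carries the sheaf $\chi=e(\sum_{k<n}\xi_k(v_k))$, and we set
$$H_\lambda(\mathcal K)=R\Gamma_c(\mathbb A_\lambda,\mathcal K\otimes\chi)[2h_\lambda-(n-1)d].$$

Call $\lambda$ *dominant* if it is non-decreasing, and then write $\Delta_\lambda$ and $\nabla_\lambda$ for the Weyl and dual Weyl modules. We normalize the Satake equivalence so that polynomial representations give sheaves on sublattices of $\mathfrak o^n$.

**2.1.1. Proposition.** *(i) If $\lambda$ is not dominant, $H_\lambda$ kills every $U_n(\mathfrak o)$-equivariant complex.*

*(ii) $H_\lambda(\mathcal S_{\Delta_\mu})$ is $\Lambda$ if $\lambda=\mu$, and zero otherwise.*

For the classical affine Grassmannian see [BGMRR]. We adapt the method of [NP].

*Proof.* The sheaf $\chi$ comes from the character $u\mapsto e(\sum u_{k,k+1}t^{\lambda_{k+1}-\lambda_k})$ of $U_n(\mathfrak k)$. This character is trivial on the stabilizer of a lattice in the orbit of $t^{\lambda-\kappa}\mathfrak o^n$ exactly when $\kappa$ is dominant. Taking $\kappa=\lambda$ gives (i).

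Let $V=\wedge^{j_1}\otimes\dots\otimes\wedge^{j_r}$. Then $\mathcal S_V$ is the pushforward of $\Lambda[\delta]$ from the space of chains $L=L^0\subset\dots\subset L^r=\mathfrak o^n$ with minuscule steps, of dimension $\delta=\sum j_i(n-j_i)$. The preimage of $\mathbb A_\lambda$ is a union of iterated affine bundles. They are indexed by the decompositions $\lambda=\epsilon^1+\dots+\epsilon^r$ with $\epsilon^i$ a weight of $\wedge^{j_i}$, and all have dimension
$$h_\lambda-\textstyle\sum\binom{j_i}2=h_\lambda+\tfrac12(\delta-(n-1)d).$$

If some partial sum $\epsilon^1+\dots+\epsilon^i$ is not dominant, the action of the stabilizer of $L^i$ shows that the cell contributes zero. Otherwise $\chi$ is constant on the cell, because the choices of $L^{i-1}$ form one orbit under the stabilizer of $L^i$. By Pieri's rule, $H_\lambda(\mathcal S_V)$ therefore lies in degree $0$, and its dimension is the multiplicity of $\Delta_\lambda$ in a Weyl filtration of $V$.

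Take the $j_i$ to be the column lengths of $\mu$. The space of chains then maps isomorphically onto the Schubert cell of $\mu$ above that cell. So the cells above bound the cohomological dimension of its intersection with $\mathbb A_\lambda$. It follows that $H_\lambda$ sends perverse sheaves into $D^{\leq0}$.

For this choice $\Delta_\mu\subset V$, and the quotient is filtered by smaller Weyl modules. Assertion (ii) follows by induction from the long exact sequence and the dimension count. ∎

Consider now the stack of inclusions $\mathcal A\subset\mathcal E$ of rank $n$ bundles with determinant divisor $D$, where $\mathcal A\in\mathrm{Bun}_{U_n}$. Saturating the flag gives a flag of $\mathcal E$ with graded pieces $\mathcal O(\lambda_kx)$, hence a finite stratification by $\lambda$. The stratum $\lambda$ is a fibration over the stack of such flagged bundles $\mathcal E$. Its fibre is $\mathbb A_\lambda$ and its structure group is $U_n(\mathfrak o)$. The sheaf $\mathcal L_\psi$ restricts to $\chi$ on the fibres.

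Call a complex $\mathcal K$ on this stack *local* if it is pulled back from the analogous stack over $\mathfrak o$. Write $\mathcal K\star\mathcal W$ for the $!$-pushforward of $\mathcal K\otimes\mathcal L_\psi$ to $\mathrm{Bun}_n$.

**2.1.2. Corollary.** *For $\mathcal K$ local, $\mathcal K\star\mathcal W$ is a finite extension of the objects $H_\lambda(\mathcal K)\otimes T_{\Delta_\lambda}\mathcal W$, with $\lambda$ dominant.*

*Proof.* Non-dominant strata contribute zero by (i). On a dominant stratum, $\chi$ is $U_n(\mathfrak o)$-equivariant and $\mathcal L_\psi\otimes\chi^{-1}$ descends to a rank one sheaf on the base of the fibration. The structure group is pro-unipotent, so the stratum contributes $H_\lambda(\mathcal K)$ tensored with the pushforward of that sheaf. Taking $\mathcal K=\mathcal S_{\Delta_\lambda}$ identifies this pushforward with $T_{\Delta_\lambda}\mathcal W$. ∎

### 2.2. An orthogonality relation

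Let $I_{\lambda\mu}$ be the space of tuples $(L,L',\theta,s)$ with $L\in\mathbb A_\lambda$, $L'\in\mathbb A_\mu$, $\theta:Q\simeq Q'$ and $s\in Q$. It carries the sheaf
$$\Xi=\chi(L)\,\chi(L')^{-1}\,e(\xi(s)-\xi'(\theta s)).$$
Let $J_{\lambda\mu}$ be the space of triples $(L,L',\theta)$ with $\xi'\theta=\xi$, with the sheaf $\chi(L)\chi(L')^{-1}$. By Lemma 1.2.1, $R\Gamma_c(I_{\lambda\mu})=R\Gamma_c(J_{\lambda\mu})[-2d]$ with these coefficients.

**2.2.1. Proposition.** *The complex $R\Gamma_c(I_{\lambda\mu},\Xi)$ vanishes unless $\lambda=\mu$ is dominant, in which case it is $\Lambda[-4h_\lambda-2d]$. Restriction to the closed subspace*
$$\mathrm{Aut}_\lambda=\{L=L'=t^\lambda\mathfrak o^n,\ s=0\}$$
*then maps it isomorphically onto the top compactly supported cohomology of this connected group, of dimension $2h_\lambda+d$.*

*Proof.* We argue by induction on $n$, the case $n=0$ being trivial. Let $\bar\lambda,\bar\mu$ be obtained by deleting the last entries.

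The module $Q$ is generated by $Q_{n-1}=\ker\xi$ and the last basis vector $b$, with the relation $v_{n-1}+t^{\lambda_n}b=0$. So $J_{\lambda\mu}$ is empty unless $\lambda_n=\mu_n$. In that case $\theta$ is given by $\bar\theta:Q_{n-1}\simeq Q'_{n-1}$ and by $y=\theta(b)-b'\in Q'_{n-1}$, subject to
$$v'_{n-1}=\bar\theta v_{n-1}+t^{\lambda_n}y .$$
Taking $s=v_{n-1}$ exhibits $J_{\lambda\mu}$ as a bundle over $I_{\bar\lambda\bar\mu}$ with fibre coordinate $y$. Its sheaf is $\Xi\otimes e(-t^{\lambda_n}\xi'_{n-1}(y))$. The integral over $y$ vanishes unless $\lambda_n\geq\mu_{n-1}$, and is then a shift by $-2(d-\lambda_n)$. This proves the first assertion.

Let $\lambda=\mu$ be dominant. The preimage of $\mathrm{Aut}_{\bar\lambda}$ in $J_{\lambda\lambda}$ is the stabilizer of $\xi$ in $\mathrm{Aut}_\lambda$. By induction, restriction from $J_{\lambda\lambda}$ to this stabilizer is an isomorphism in top degree. Equivalently, restriction from $I_{\lambda\lambda}$ to $\mathrm{Aut}_\lambda\times Q$ is an isomorphism in top degree.

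It remains to restrict to $s=0$. The element $\xi$ has maximal order in $Q^\vee$, so $\theta\mapsto\xi-\xi\theta$ is smooth with connected fibres onto an open neighbourhood of $0$ in $Q^\vee$. Our map is the pullback of the corresponding map $\delta_0[-2d]\to\Lambda$ on $Q^\vee$, where $\delta_0$ is the skyscraper sheaf at $0$. The latter is an isomorphism on $R\Gamma_c(Q^\vee,-)$, by Lemma 1.2.1 with $Q$ and $Q^\vee$ exchanged. So its pullback is an isomorphism in top degree. ∎

### 2.3. Square-root cancellation

**2.3.1. Proposition.** *Let $\lambda\in\mathbb N^n$ and $\mu\in\mathbb N^{n'}$ be dominant of sum $d$. On the space of triples $(L,L',\theta:Q\simeq Q'^\vee)$, the sheaf $\chi(L)\chi(L')e(\xi(\theta^{-1}\xi'))$ has no compactly supported cohomology in degrees greater than $2h_\lambda+2h_\mu+d$.*

*Proof.* Let $\mathcal M$ be the stack of pairs $(Q,s)$, with $Q$ torsion of length $d$ and $s\in Q$. The orbit of $s$ under $\mathrm{Aut}(Q)$ is a dense open subset of $\mathrm{End}(Q)s$, and there are finitely many submodules of this form. So $\mathcal M$ has finitely many points $y$. Each is locally closed and is the classifying stack of a connected smooth group.

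For a nonzero bounded above complex $F$ on $\mathcal M$, put
$$w(F)=\max\{\,i-\dim\mathrm{Aut}(y)\ :\ H^i(F_y)\neq0\,\}.$$
Stratifying shows that $R\Gamma_c(\mathcal M,F\otimes F')\in D^{\leq w(F)+w(F')}$.

We claim that $H_c^{2w(F)}(\mathcal M,F\otimes F)\neq0$. Choose $y$ realizing the maximum such that no other point of its closure $\bar y$ does. The boundary of $y$ contributes only in degrees at most $2w(F)-2$, so $H_c^{2w(F)}(\bar y,F\otimes F)\neq0$. Restriction to $\bar y$ is surjective in this degree, which proves the claim.

Let $F$ be the $!$-pushforward of $\chi(L)e(\xi(s))$ under $(L,s)\mapsto(Q,s)$. Let $F'$ be that of $\chi(L')$ under $L'\mapsto(Q'^\vee,\xi')$. The action of diagonal matrices with alternating signs shows that neither changes when $\psi$ is inverted. Hence $F\otimes F$ computes the cohomology of $I_{\lambda\lambda}$, and $F'\otimes F'$ that of $J_{\mu\mu}$. Proposition 2.2.1 gives $w(F)=2h_\lambda+d$ and $w(F')=2h_\mu$. The cohomology to be bounded is that of $F\otimes F'$. ∎

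## 3. Study of the Rankin–Selberg kernel

### 3.1. The mirabolic filtration

For $0\leq k\leq n$, let $Y_k$ classify the following data:

- rank $n$ bundles $\mathcal E,\mathcal E'$ of degree $d$;
- fibrewise injections $\mathcal A\subset\mathcal E$ and $\mathcal A'\subset\mathcal E'$, with $\mathcal A,\mathcal A'\in\mathrm{Bun}_{U_k}$;
- an isomorphism $\theta:\mathcal E/\mathcal A\simeq\mathcal E'/\mathcal A'$ and a section $s$ of $\mathcal E/\mathcal A$.

For $k<n$ we require $\mathcal E'$, but not $\mathcal E$, to have positive slopes. Let $\xi$ be the class of the extension $\mathcal E/\mathcal A_{k-1}$ of $\mathcal E/\mathcal A$ by $\mathcal O$, with $\xi=0$ for $k=0$, and define $\xi'$ likewise. Put $\omega=\omega_{\mathcal E'/\mathcal A'}$ and
$$\mathcal Y_k(A)=\mathrm{pr}_{\mathcal E,!}\Big(\mathrm{pr}_{\mathcal E'}^*A\otimes\mathcal L_\psi(\mathcal A)\,\mathcal L_\psi(\mathcal A')^{-1}\,e(\xi(s)-\xi'(\theta s))\otimes\omega^{k+1}\Big).$$
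Thus $\mathcal Y_0$ is the identity. We write $\mathcal Y$ for $\mathcal Y_n$, in any rank.

**3.1.1. Proposition.** *Let $A$ be supported on bundles of degree $d$ with positive slopes. There is a natural map $\mathcal Y(A)\to A$. Its cone is a finite extension of a twist of $A[2d]$ and of the objects*
$$\mathrm{Eis}\,(\mathcal Y\boxtimes\mathrm{id})(\mathrm{CT}^mA)'\,[2(k+1)d-2(n+1)m],\qquad 0<k<n,\quad 0\leq m<d .$$
*Here the prime denotes a twist depending only on $n$ and $k$.*

*Proof.* Let $k<n$, and consider the open part of $Y_k$ where $s$ is not torsion. There $s$ and $\theta s$ prolong $\mathcal A$ and $\mathcal A'$ to objects of $\mathrm{Bun}_{U_{k+1}}$, and $\theta$ induces an isomorphism of the new quotients which matches the two extension classes. Conversely such an isomorphism lifts uniquely, because the quotients have no nonzero map to $\mathcal O$.

By Lemma 1.2.1, this is the locus obtained from $Y_{k+1}$ by integrating out its section. So the open part contributes $\mathcal Y_{k+1}$. We obtain maps $\mathcal Y_n\to\dots\to\mathcal Y_0$, and the cone of $\mathcal Y_{k+1}\to\mathcal Y_k$ comes from the closed part of $Y_k$ where $s$ is torsion. For $k=0$ it is $A\otimes\omega$.

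For $k>0$, stratify the closed part by the degree $m$ of the saturation $\mathcal B$ of $\mathcal A$, as in [HHS]. Put $Q=\mathcal B/\mathcal A$ and $\mathcal G=\mathcal E/\mathcal B$, and similarly with primes. Then $\theta$ induces isomorphisms $Q\simeq Q'$ and $\mathcal G\simeq\mathcal G'$. Given these, the possible $\theta$ form a torsor under $H^0(\mathcal G'^\vee\otimes Q')$, which has dimension $m(n-k)$. The sheaf is constant along this torsor, since $s\in H^0(Q)$.

Integrating along the torsor leaves the correspondence which defines $\mathrm{Eis}\,(\mathcal Y\boxtimes\mathrm{id})\,\mathrm{CT}^m$, with the additional factor
$$\omega_{\mathcal E'}^{k+1}\otimes\omega_{Q'}^{-k-1}\otimes\omega_{\mathcal G'^\vee\otimes Q'}^{-1}.$$
Each term here is, up to inversion, a dualizing complex of a stack of extensions or a ratio of two such. By Theorem 1.1.1 the factor is a twist on $(\mathcal B',\mathcal G')$, shifted as stated. ∎

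For $A$ on the component of degree $d_0$, put
$$Z_NA=\mathcal Y(A(N))(-N).$$
If $A$ has finite support and $N$ is large, we get a natural map $\gamma_N:Z_NA\to A$. Call its cone $\mathrm{Err}_NA$. Substituting $d=d_0+nN$ and $m=kN-\nu$, we see that $\mathrm{Err}_NA$ is a finite extension of a twist of $A[2d]$ and of the objects
$$\mathrm{Eis}\,(Z_N\boxtimes\mathrm{id})(\mathrm{CT}^{-\nu}A)'\,[\,2N(n-k)+2(n+1)\nu+2(k+1)d_0\,].\tag{3.1.2}$$

### 3.2. Comparison with a Hecke operator

Let $V_0$ be the standard representation, so that $T_{V_0}$ passes from $\mathcal A$ to $\mathcal E\supset\mathcal A$. Put $\mathbb V=V_0\boxtimes V_0^*$.

Let $\mathcal H\to\mathrm{Div}^d$ be the local Hecke stack of pairs $(\mathcal A\subset\mathcal E,\ \mathcal A'\subset\mathcal E')$ with the same determinant divisor. On it, the sheaf of a representation $V_1\boxtimes V_2^*$ is $\mathcal S_{V_1}\boxtimes\mathbb D\mathcal S_{V_2}$. In the abelian category of relative perverse sheaves [FS, VI.7], define
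$$\mathcal R_d=\big(\mathrm{sum}_*\,\mathcal S_{\mathbb V(1)^{\boxtimes d}}\big)^{\mathfrak S_d},\qquad\mathrm{sum}:(\mathrm{Div}^1)^d\to\mathrm{Div}^d .$$
Here $(1)$ is the cyclotomic twist, so that $\Lambda(1)[2]$ is the dualizing complex of $\mathrm{Div}^1$.

The fibre of $\mathcal R_d$ at $D=\sum d_x\,x$ corresponds to the product of divided powers $\boxtimes_x\Gamma^{d_x}\mathbb V$. This is the regular bimodule of the tensor product $S$ of the Schur algebras $S(n,d_x)$. By the Cauchy filtration, the fibre is an extension of the sheaves $\mathcal S_{\Delta_\lambda}\boxtimes\mathcal S_{\Delta_\lambda}$, each occurring once.

Let $\iota:\mathrm{Isom}(\mathcal E/\mathcal A,\mathcal E'/\mathcal A')\to\mathcal H$ be the projection, and put $\mathcal J_d=\iota_!\,\omega^{n+1}[-2d]$.

**3.2.1. Lemma.** *The complex $\mathcal J_d$ lies in ${}^pD^{\leq0}$. There is a map $\mathcal J_d\to\mathcal R_d$ which is surjective on ${}^pH^0$ over every geometric point of $\mathrm{Div}^d$.*

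*Proof.* The Schubert cell of type $\lambda$ has dimension $nd-\dim\mathrm{Aut}_\lambda$. This gives the first assertion.

Over multiplicity-free divisors, $\iota$ is a torsor under a form of $\mathbb G_m^d$, and $\mathcal R_d=\omega^n[-2d]$. There we take the trace map. If $j$ is the inclusion of the locus of distinct legs, then ${}^pH^0Rj_*j^*\mathcal S=\mathcal S$ for every Satake sheaf $\mathcal S$, by the proof of [FS, VI.9.3]. So our map extends uniquely to a map $\mathcal J_d\to\mathrm{sum}_*\mathcal S_{\mathbb V(1)^{\boxtimes d}}$. By uniqueness it is $\mathfrak S_d$-invariant, hence factors through $\mathcal R_d$.

Fix $D$ and trivialize $\mathcal E$ and $\mathcal E'$. The two projections $q_1,q_2$ from $\mathrm{Isom}$ to the space of sublattices are smooth with dualizing complex $\omega^n$, since their fibres are spaces of surjections $\mathfrak o^n\to Q$. Satake sheaves are universally locally acyclic. Hence, for $S$-modules $V_1$ and $V_2$, a map $\mathcal J_d\to\mathcal S_{V_1}\boxtimes\mathbb D\mathcal S_{V_2}$ gives by adjunction a map $q_2^*\mathcal S_{V_2}\to q_1^*\mathcal S_{V_1}$.

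Restricting to the identity section of $\mathrm{Isom}$, we obtain maps on $H^0$
$$\mathrm{Hom}_S(V_2,V_1)=\mathrm{Hom}(\mathcal R_d,\mathcal S_{V_1}\boxtimes\mathbb D\mathcal S_{V_2})\to\mathrm{Hom}(\mathcal J_d,\mathcal S_{V_1}\boxtimes\mathbb D\mathcal S_{V_2})\to\mathrm{Hom}_S(V_2,V_1).$$
The composite is natural in $V_1$ and $V_2$, so it is multiplication by a central element $z\in S$.

Take $V_1=V_2=V_0^{\otimes d}$, and start from the tautological map out of $\mathcal R_d$. The construction then makes sense over all of $(\mathrm{Div}^1)^d$. It gives a map of Satake sheaves which is invertible where the legs are distinct, hence everywhere by [FS, VI.9.3]. So $z$ is invertible on a faithful $S$-module, and is a unit.

The first arrow above is therefore always injective. Every simple perverse sheaf over $D$ has the form $\mathcal S_{V_1}\boxtimes\mathbb D\mathcal S_{V_2}$. So the cokernel of ${}^pH^0\mathcal J_d\to\mathcal R_d$ has no simple quotient, and vanishes. ∎

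**3.2.2. Proposition.** *For $A$ on the component of degree $d$, there is a natural isomorphism*
$$\mathcal Y(A)\simeq(\mathrm{id}\boxtimes\mathrm{coeff})\,R\Gamma\big(\mathrm{Div}^d,T_{\mathcal R_d}(\mathcal W\boxtimes A)\big)[2d].$$

*Proof.* Both sides are given by kernels pushed forward from the stack of pairs $(\mathcal A\subset\mathcal E,\ \mathcal A'\subset\mathcal E')$ with a common divisor $D$, where $\mathcal A,\mathcal A'\in\mathrm{Bun}_{U_n}$. Restriction to $s=0$, followed by $\mathcal J_d[2d]\to\mathcal R_d[2d]$, maps the first kernel to the second.

Fix $D$, and use the stratification and the fibrations described before Corollary 2.1.2. It suffices to show that
$$R\Gamma_c(I_{\lambda\mu},\Xi)[2nd]\longrightarrow R\Gamma_c\big(\mathbb A_\lambda\times\mathbb A_\mu,\ \mathcal R_d\otimes(\chi\boxtimes\chi^{-1})\big)$$
is an isomorphism. By Propositions 2.2.1 and 2.1.1, both sides vanish unless $\lambda=\mu$ is dominant. In that case both are lines in degree $4h_\lambda-2(n-1)d$.

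Restrict to the point $(t^\lambda\mathfrak o^n,t^\lambda\mathfrak o^n)$. This degree is the highest one allowed there by perversity. By Proposition 2.2.1, the left side maps onto the stalk of $\mathcal J_d$ in this degree. By Lemma 3.2.1, that stalk maps onto the stalk of $\mathcal R_d$. The latter is nonzero, because $S$ surjects onto the endomorphism algebra of its simple module of weight $\lambda$. So our map between lines is nonzero. ∎

### 3.3. Spectral interpretation

Let $\mathbb L$ be $\mathbb V$ or $\mathbb V(1)^*$, viewed as a vector bundle on $X_P\times X_P$ with an action of $\Pi$. Form the colimit over $B\Pi$ of the commutative algebra $\mathrm{Sym}\,\mathbb L$ in $\mathrm{IndPerf}(X_P\times X_P)$. Let $\Sigma_d(\mathbb L)$ be its part of degree $d$.

**3.3.1. Lemma.** *(i) $\Sigma_d(\mathbb L)$ is a colimit of objects $\mathrm{Sym}^d(\mathbb L^{\oplus r})$.*

*(ii) It is perfect, and $\Sigma_d(\mathbb V)\simeq\Sigma_d(\mathbb V(1)^*)^\vee[2d]$.*

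*(iii) For $B\in\mathcal D_P\otimes\mathcal D_P$, naturally $\Sigma_d(\mathbb V)*B\simeq R\Gamma(\mathrm{Div}^d,T_{\mathcal R_d}B)[2d]$.*

*Proof.* Replace $B\Pi$ by an arbitrary space $\mathsf S$ over it. The construction commutes with sifted colimits in $\mathsf S$, and on finite sets it is $\mathrm{Sym}^d(\bigoplus_{\mathsf S}\mathbb L)$. This proves (i). It also identifies $\Sigma_d(\mathbb L)$ with the Dold–Puppe derived symmetric power of the chain complex $C_*(\Pi,\mathbb L)$.

The trivial $\Lambda[\Pi]$-module has a resolution of length two by finitely generated projectives. So $C_*(\Pi,\mathbb L)$ is homotopy equivalent to a complex of vector bundles $C_2\to C_1\to C_0$. Its derived symmetric power is then a bounded complex of vector bundles, hence perfect.

This derived power is computed by the Koszul–Tate complex
$$\bigoplus_{i+j+k=d}\Gamma^iC_2\otimes\wedge^jC_1\otimes\mathrm{Sym}^kC_0 .$$
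Indeed, the divided powers on the chains of a simplicial commutative ring give a comparison map. On the graded pieces of the filtration by the terms $C_i$, it is the décalage isomorphism of [Il, I.4.3]. The shape of this complex is preserved by duality, up to the shift $[2d]$. Tate duality [FS, VIII.2] gives $C_*(\Pi,\mathbb V(1)^*)^\vee[2]=C_*(\Pi,\mathbb V)$, and (ii) follows.

For (iii), take $\mathbb L=\mathbb V(1)^*$. Let $\mathsf I$ be the category of finite sets $I$ with positive weights $m_i$ of sum $d$, where morphisms add up weights along fibres. For $\alpha:I\to J$ in $\mathsf I$, put
$$\mathbb L_\alpha=\boxtimes_{j\in J}\ \otimes_{\alpha(i)=j}\mathrm{Sym}^{m_i}\mathbb L .$$
We claim that $\Sigma_d(\mathbb L)=\mathrm{colim}_\alpha\,C_*(\Pi^J,\mathbb L_\alpha)$, the colimit being over the twisted arrows of $\mathsf I$.

Both sides extend to functors of $\mathsf S$ which commute with sifted colimits, so we may take $\mathsf S$ finite. Group the terms according to the weighted subset $D\subset\mathsf S$ which is the image of $J$. For fixed $D$ the term depends only on $I\to D$. The colimit is then taken over $\mathsf I_{/D}$, which has a final object, and equals $\otimes_{x\in D}\mathrm{Sym}^{d_x}\mathbb L_x$. This proves the claim.

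For compact $B$, the claim, duality and (1.3.2) give
$$\Sigma_d(\mathbb L)^\vee*B=\lim_\alpha R\Gamma\big((\mathrm{Div}^1)^J,T_{\mathbb L_\alpha^*}B\big).$$
Let $f_\alpha:(\mathrm{Div}^1)^J\to\mathrm{Div}^d$ be the weighted sum. Restriction to diagonals gives a map $\mathcal R_d\to\lim_\alpha f_{\alpha*}\mathcal S_{\mathbb L_\alpha^*}$. This limit is a totalization of finite sums of perverse sheaves, so it commutes with all functors of bounded amplitude. On the fibre at $D$ the map is therefore an isomorphism, by the dual of the computation just made. Together with (ii), this proves (iii) for compact $B$, and by continuity in general. ∎

**3.3.2. Proposition.** *For $A\in\mathcal D_P$ of degree $d_0$, the object $ac(A)$ is naturally the colimit of a sequence whose terms are the components in $\mathcal D_P$ of the $Z_NA$.*

*Proof.* The category $\mathrm{IndPerf}(B\hat G)$ consists of the modules in $\mathrm{IndPerf}(B\hat G^2)$ over $\mathcal O(\hat G)=(\mathrm{Sym}\,\mathbb V)[\det^{-1}]$. Take colimits over the connected space $B\Pi$ and apply Theorem 1.3.1(ii). We find that the kernel of the identity functor of $\mathrm{IndPerf}(X_P)$ is
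$$\mathcal O_\Delta=\Big(\bigoplus_d\Sigma_d(\mathbb V)\Big)[\det{}^{-1}]=\mathrm{colim}_N\ \bigoplus_d\Sigma_d(\mathbb V)\otimes(\det{}^{-N}\boxtimes\det{}^N).$$
By linearity, $ac(A)=(\mathrm{id}\boxtimes\mathrm{coeff})(\mathcal O_\Delta*(\mathcal W_P\boxtimes A))$. Only $d=d_0+nN$ contributes to the $N$-th term. Since $T_{\det}A=A(1)$, Lemma 3.3.1 and Proposition 3.2.2 identify that term. ∎

The counit of the adjunction thus gives a second natural map $\phi_N:Z_NA\to A$. We shall not need to know that it equals $\gamma_N$.

*Remark:* if $A=T_V\mathcal W_P$, the counit $ac(A)\to A$ has a section. By compactness, $\phi_N$ has a section for large $N$.

## 4. Study of the functor $c$

### 4.1. The error terms

**4.1.1. Proposition.** *Let $G'$ be a product of general linear groups, and let $A,B$ be compact on $\mathrm{Bun}_n^{d_0}\times\mathrm{Bun}_{G'}$. There is a constant $C$ such that, for large $N$,*
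$$\mathrm{Hom}(\mathrm{Err}_NA,B)\in D^{\geq2N-C}.$$
*In particular $\mathrm{Hom}(Z_NA,B)$ is bounded below uniformly for large $N$.*

*Proof.* We argue by induction on $n$; the factor $G'$ is there for the induction. The twist of $A[2d]$ satisfies the bound.

By adjunction, the term (3.1.2) contributes
$$\mathrm{Hom}\big((Z_N\boxtimes\mathrm{id})A_\nu,B_\nu\big)\,[-2N(n-k)-2(n+1)\nu-2(k+1)d_0].$$
Here $A_\nu$ is a twist of $\mathrm{CT}^{-\nu}A$, and $B_\nu$ is the corresponding component of the right adjoint of $\mathrm{Eis}$ applied to $B$. Both are independent of $N$, and compact by Theorem 1.1.1.

The degrees of the subbundles of the finitely many bundles in the support of $A$ are bounded above. So $A_\nu=0$ for $\nu\ll0$. The same argument for $B$ and the opposite parabolic gives $B_\nu=0$ for $\nu\gg0$. Only finitely many $\nu$ remain, and the induction hypothesis for $GL_k$ applies to each. ∎

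### 4.2. Full faithfulness

**4.2.1. Theorem.** *For compact $A,B\in\mathcal D$, the map $\mathrm{Hom}(A,B)\to\mathrm{Hom}(cA,cB)$ is an isomorphism.*

*Proof.* We work in one $\mathcal D_P$ and one degree $d_0$, and replace $Z_N$ by its component in $\mathcal D_P$.

Given finitely many compact objects, Proposition 4.1.1 shows that, for large $N$, precomposition with $\gamma_N$ is bijective on the morphisms between any two of them. For each such object $A$ there is then a unique endomorphism $z_A$, depending on $N$, with $\phi_N=z_A\gamma_N$. By naturality of $\gamma_N$ and $\phi_N$, we have $fz_A=z_Bf$ for every $f:A\to B$. We claim that for each compact $B$, the map $z_B$ is invertible for large $N$.

Suppose first that $B=T_V\mathcal W_P$. By the remark ending §3.3, $z_B$ has a right inverse. Composition with $z_B$ is then a surjective endomorphism of the noetherian $\mathfrak Z$-module $H^0\mathrm{End}(B)$. It is therefore bijective, and $z_B$ is invertible.

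For general $B$, choose $N_0$ with $\mathrm{Hom}(\mathrm{Err}_{N_0}B,B)\in D^{\geq3}$. If $B'$ is the cone of any endomorphism of $B$, then $\mathrm{Hom}(\mathrm{Err}_{N_0}B',B')\in D^{\geq2}$. So $Z_{N_0}B'=0$ forces $B'=0$.

The kernel of $Z_{N_0}$ on $X_P\times X_P$ is perfect, hence is built from finitely many external products of representations. So there is a single $V$, depending only on $N_0$, such that $\mathrm{Hom}(T_V\mathcal W_P,B')=0$ forces $Z_{N_0}B'=0$.

The complex $\mathrm{Hom}(T_V\mathcal W_P,B)$ is bounded. For large $N$, the map $z_B$ acts on its cohomology as $z_{T_V\mathcal W_P}$ does, hence invertibly. The cone of $z_B$ therefore vanishes, which proves the claim.

Thus, for each $i$, the map $\phi_N^*:H^i\mathrm{Hom}(A,B)\to H^i\mathrm{Hom}(Z_NA,B)$ is bijective for large $N$. By Proposition 3.3.2,
$$\mathrm{Hom}(A,B)=\lim_N\mathrm{Hom}(Z_NA,B)=\mathrm{Hom}(acA,B)=\mathrm{Hom}(cA,cB).\qquad∎$$

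## 5. Study of the functor $a$

We prove by induction on $n$ that $a$ is fully faithful. In §§5.1 and 5.2 we assume this for all proper Levi subgroups.

### 5.1. Constant terms of the Whittaker sheaf

Let $M=GL_k\times GL_{n-k}$. Let $\mathcal T\subset D(\mathrm{Bun}_M)$ be the closure, under colimits and extensions, of the objects $T_V\mathcal W_M$ with $V$ having a good filtration. Define $\mathcal T^-$ likewise with $\psi^{-1}$.

Tensor products of modules with good filtration again have one, so they have no higher cohomology. By induction and Theorem 1.3.1(i), $\mathrm{coeff}(T_V\mathcal W_M)$ lies in degree $0$ for such $V$. This has two consequences.

- (a) We have $R\Gamma_c(\mathrm{Bun}_M,F\otimes F^-)\in D^{\leq0}$ for $F\in\mathcal T$ and $F^-\in\mathcal T^-$. Indeed the transpose of $T_V$ is the Hecke operator of the Chevalley twist of $V$, by [FS, VI.12].
- (b) The class $\mathcal T$ is stable under twists, under $T_V$ for $V$ with good filtration, and under $Z_N\boxtimes\mathrm{id}$. The last point follows from Lemma 3.3.1(i), since $\mathrm{Sym}^d(\mathbb V^{\oplus r})$ is filtered by external products of dual Weyl modules.

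**5.1.1. Lemma.** *We have $\mathrm{CT}^{-\nu}\mathcal W=0$ for $\nu<0$. For $\nu\geq0$ it equals $R\Gamma_c(\mathrm{Div}^\nu,\Omega)$ for a complex $\Omega$ on $\mathrm{Bun}_M\times\mathrm{Div}^\nu$. At a divisor with $j$ distinct points, the fibre of $\Omega$ lies in $\mathcal T[2j-(n+1)\nu]$.*

*Proof.* We must push $\mathcal L_\psi(\mathcal A)$ forward from the stack of exact sequences $0\to\mathcal B\to\mathcal A\to\mathcal G\to0$ with $\mathcal A\in\mathrm{Bun}_{U_n}$ and $\deg\mathcal B=-\nu$. This stack is empty for $\nu<0$.

We first show that the closed locus $\mathcal B\cap\mathcal A_{n-k}\neq0$ contributes zero. After stratifying, we may fix $\mathcal B$ and $\mathcal G$, the saturated flags induced on them, and the maps between their graded pieces and those of $\mathcal A$. There is an index $i$ such that the rank of $\mathcal B\cap\mathcal A_\bullet$ jumps at $i$ but not at $i+1$. Put $\mathcal B_i=\mathcal B\cap\mathcal A_i$, and let $\mathcal G^i$ be the torsion-free quotient of $\mathcal A/(\mathcal B+\mathcal A_i)$.

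The sheaf $\mathcal Hom(\mathcal G^i,\mathcal B_i)$ acts on $\mathcal A$ by $h\mapsto1+h$, preserving the flag and all the fixed data. It maps nontrivially to $\mathcal Hom(\mathrm{gr}_{i+1}\mathcal A,\mathrm{gr}_i\mathcal A)=\mathcal O$. Choose a line bundle $\mathcal N$ of negative degree mapping to it, with nonzero composite $\mathcal N\to\mathcal O$.

Twisting by $\mathcal N$-torsors is an action of $H^1(\mathcal N)$ on our fibre. Under it, $\mathcal L_\psi$ is equivariant for the pullback of $e$ along $H^1(\mathcal N)\to[*/K]$. This pullback is nontrivial, because the corresponding $K$-torsor $H^0(\mathcal O/\mathcal N)$ is connected. So the fibre has no cohomology.

On the open locus, $\mathcal A$ is the fibre product of $\mathcal G$ and $\mathcal A/\mathcal A_{n-k}$ over a torsion sheaf of length $\nu$. The data therefore amount to two inclusions
$$\mathcal A_{n-k}\subset\mathcal G,\qquad(\mathcal A/\mathcal A_{n-k})^\vee\subset\mathcal B^\vee,$$
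with cokernels $Q$ and $Q'$, together with an isomorphism $\theta:Q\simeq Q'^\vee$. The common divisor gives the map to $\mathrm{Div}^\nu$, and hence $\Omega$. Up to signs, the sheaf $\mathcal L_\psi(\mathcal A)$ is the product of the sheaves $\mathcal L_\psi$ of the two blocks and of $e(\xi(\theta^{-1}\xi'))$.

Fix the divisor $\sum\nu_x\,x$ and integrate over $\theta$. We get a local complex, to which Corollary 2.1.2 applies in both variables. So the fibre of $\Omega$ is an extension of objects $H_{\lambda\mu}\otimes T_\Delta\mathcal W_M$. Here $\Delta$ is a tensor product, over the points $x$, of two Weyl modules of degree $\nu_x$, one for each block. By Proposition 2.3.1, $H_{\lambda\mu}$ lies in degrees at most
$$\nu+(n-k-1)\nu+(k-1)\nu=(n-1)\nu .$$

A Schur algebra of degree $r\geq1$ has global dimension at most $2(r-1)$, by [To]. This dimension is twice the largest projective dimension of a Weyl module, by [MO]. So every module over it has a right resolution of length at most $r-1$ by modules with good filtration. Hence $T_\Delta\mathcal W_M\in\mathcal T[-2(\nu-j)]$, and the lemma follows. ∎

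**5.1.2. Proposition.** *Let $V$ be a tensor product of minuscule representations. There is a constant $C$ such that, for all $N\geq1$,*
$$\mathrm{coeff}(T_V\,\mathrm{Err}_N\mathcal W)\in D^{\leq C-2N}.$$

*Proof.* The twist of $\mathcal W[2nN]$ satisfies the bound. For the term (3.1.2), use the remark in §1.1 and the projection formula. Up to bounded shifts, its contribution is built from the complexes
$$R\Gamma_c\Big(\mathrm{Bun}_M,\ T_{V'}(Z_N\boxtimes\mathrm{id})(\mathrm{CT}^{-\nu}\mathcal W)'\otimes\mathrm{CT}^{-\nu'}\mathcal W^-\Big)[2N(n-k)+2(n+1)\nu],$$
where $|\nu-\nu'|$ is bounded in terms of $V$.

By Lemma 5.1.1, before the shift this is the compactly supported cohomology of a complex on $\mathrm{Div}^\nu\times\mathrm{Div}^{\nu'}$. Consider a stratum where the two divisors have $j$ and $j'$ distinct points. By (a) and (b), the stalks there lie in degrees at most $(n+1)(\nu+\nu')-2(j+j')$. The stratum is smooth of dimension $j+j'$. So the cohomology lies in degrees at most $(n+1)(\nu+\nu')$. After the shift this is at most $C-2N(n-k)$. ∎

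### 5.2. Full faithfulness

**5.2.1. Theorem.** *The unit $\mathcal O_X\to\mathfrak E=c(\mathcal W)$ is an isomorphism. Equivalently, $a$ is fully faithful.*

*Proof.* We work on $X_P$.

*Step 1: the algebra $\mathfrak E$ is idempotent.* Fix $V$ as in Proposition 5.1.2 and a degree $i$. The maps $\gamma_N$ and $\phi_N$ induce two $\mathfrak Z$-linear maps
$$H^i\mathrm{Hom}(\mathcal W_P,T_VZ_N\mathcal W_P)\longrightarrow H^i\mathrm{Hom}(\mathcal W_P,T_V\mathcal W_P).$$
For large $N$ the first is bijective by Proposition 5.1.2, and the second is surjective by the remark ending §3.3. The target is a noetherian module, so the second is bijective too.

These $V$ generate $\mathrm{Perf}(X_P)$, since their direct summands include all indecomposable tilting modules. Passing to the colimit in $N$, we see that $cac(\mathcal W)\to c(\mathcal W)$ is an isomorphism. This map is the multiplication $\mathfrak E\otimes\mathfrak E\to\mathfrak E$.

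*Step 2: the pullback $E$ of $\mathfrak E$ to $\mathrm{Spec}\,R_P$ is $R_P$.* We have $E=\mathrm{Hom}(\mathcal O,\mathfrak E\otimes\mathcal O(\hat G))$, where $\mathcal O(\hat G)$ is the regular representation. By [Ne], an idempotent algebra over a noetherian ring is the localization away from a specialization-closed subset. By equivariance, this subset is here a union of $\hat G$-stable closed sets. Suppose it is nonempty. It then contains the orbit of a semisimple representation $\rho=\rho_1\oplus\dots\oplus\rho_r$, with each $\rho_i$ irreducible of dimension $n_i$.

This orbit is cut out, as a set, by finitely many invariant functions and by the vanishing of finitely many elements of $\ker(\Lambda[\Pi]\to\mathrm{End}\,\rho)$. Let $\kappa$ be the Koszul complex of the resulting section of a sum of copies of $\mathcal O$ and of $\mathrm{End}\,V_0$. Then $\kappa\otimes E=0$.

By compactness of $\mathcal O$, there is a finite-dimensional subrepresentation $F\subset\mathcal O(\hat G)$, containing the constants, such that the natural map $u:\mathcal O\to\kappa\otimes F$ satisfies $u\otimes\mathfrak E=0$. Each $cA$ is an $\mathfrak E$-module, so $u\otimes cA=0$. By Theorem 4.2.1,
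$$u*A=0\quad\text{for every compact }A\in\mathcal D_P .$$
We now produce an $A$ for which this fails.

Suppose $r=1$. Near $\rho$, the stack $X_P$ is a $\mathbb G_m$-gerbe over its coarse space. So invariant functions suffice to define $\kappa$, and $\mathcal O\to F\otimes\mathcal O$ splits after localization at $\rho$. By [Vi] and [FS, IX.7.4] there is a supercuspidal representation $\pi$ with parameter $\rho$. It is generic, and the surjection $\mathcal W_P\to\pi$ factors through $\kappa*\mathcal W_P$. Hence $u*\mathcal W_P\neq0$.

Suppose $r>1$, and put $M=\prod GL_{n_i}$. Let $i_b$ be the inclusion of the stratum of a bundle $\bigoplus\mathcal O(s_i)^{n_i}$. We use the following fact, shown in the proof of [FS, IX.7.2]. Given finitely many representations $V$ of powers of $\hat G$, if the gaps between the integers $s_i$ are large, then $i_b^*T_Vi_{b!}$ is identified with the functor $i_1^*T_{V|\hat M}\,i_{1!}$ for $M$. The identification respects morphisms, fusion and the Weil group actions, the last through an unramified twist of the embedding of $L$-groups. Let $\rho_M$ be the parameter of $M$ which this embedding sends to $\rho$.

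Take $A=i_{b!}\mathcal W_{M,P}$. For a perfect complex $\mathcal F$, let $\Theta(\mathcal F)$ be the localization at $\rho_M$ of $\mathrm{coeff}_M(i_b^*(\mathcal F*A))$. By induction, for each term $V$ of $\kappa\otimes F$, the complex $\Theta(V)$ is the localization of $R\Gamma(X_{M,P},V)$. It lies in degree $0$, since $X_{M,P}$ is a gerbe under a torus near $\rho_M$.

The differentials of $\kappa$ are built from morphisms of representations and elements of $\Pi$, because invariant functions are excursion operators [FS, VIII.3.6]. So $\Theta$ sends them to their restrictions to $X_{M,P}$, which vanish at $\rho_M$. Evaluation at $\rho_M$ therefore defines a map $H^0\Theta(\kappa\otimes F)\to F$. It sends $\Theta(u)(1)$ to the constant function $1$. Hence $u*A\neq0$, and this contradiction completes Step 2.

*Step 3.* Let $\mathfrak C$ be the cone of $\mathcal O\to\mathfrak E$. Its pullback to $\mathrm{Spec}\,R_P$ vanishes by Step 2. In $\mathrm{IndPerf}(X_P)$, the object $\mathcal O$ is the totalization of the objects $\mathcal O\otimes\mathcal O(\hat G)^{\otimes m}$ with $m\geq1$, which are direct images from $\mathrm{Spec}\,R_P$. So $\mathrm{Hom}(\mathfrak C,\mathcal O)=0$, and $\mathcal O\to\mathfrak E$ has a retraction. Then $\mathfrak C$ is a direct summand of $\mathfrak C\otimes\mathfrak E$, which vanishes by Step 1. ∎

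### 5.3. Consequences for eigensheaves and the Lubin–Tate tower

Let $b$ be basic, with associated inner form $G_b$ of $GL_n$. For an open pro-$p$ subgroup $H\subset G_b(K)$, put
$$\mathfrak A_{b,H}=c\big(i_{b!}\,\text{c-Ind}_H^{G_b(K)}\Lambda\big).$$

**5.3.1. Corollary.** *Let $(\mathcal M_H)_H$ be the local Shimura variety of $(GL_n,b,\mu)$, of dimension $\delta$. Let $V_\mu$ be the minuscule representation whose Hecke operator computes its cohomology. For open pro-$p$ subgroups $H\subset GL_n(K)$ and $H'\subset G_b(K)$, there is an isomorphism*
$$R\Gamma_c(\mathcal M_H,\Lambda)^{H'}[\delta](\delta/2)\simeq\mathrm{Hom}\big(\mathfrak A_{b,H'},V_\mu\otimes\mathfrak A_{1,H}\big),$$
*compatible with $W_K$ and with both Hecke algebras. This applies in particular to the Lubin–Tate tower.*

*Proof.* By [FS, IX.3], the left side is $\mathrm{Hom}(i_{b!}\text{c-Ind}_{H'}\Lambda,\ T_{V_\mu}i_{1!}\text{c-Ind}_H\Lambda)$. Apply Theorem 4.2.1 and the linearity of $c$. ∎

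**5.3.2. Corollary.** *Every continuous $\rho:W_K\to GL_n(\Lambda)$ is the eigenvalue of a Hecke eigensheaf $\mathrm{Aut}_\rho\in\mathcal D$ with $\mathrm{coeff}(\mathrm{Aut}_\rho)=\Lambda$.*

*Proof.* Let $x:\mathrm{Spec}\,\Lambda\to X$ be the point $\rho$, and put $\mathrm{Aut}_\rho=a(x_*\Lambda)$. The projection formula gives the eigensheaf structure, as in [AL1]. By Theorem 5.2.1, the Whittaker coefficient is $\mathrm{Hom}(\mathcal O,x_*\Lambda)=\Lambda$. ∎

Finally, let $O$ be the ring of integers of a finite extension of $W(\Lambda)[1/\ell]$ containing $\sqrt q$, with uniformizer $\varpi$. Let $\mathcal W_O$ be the Whittaker sheaf with coefficients in $O$.

**5.3.3. Corollary.** *For every tilting module $V$ over $O$, the cohomology groups of $\mathrm{coeff}(T_V\mathcal W_O)$ are torsion-free.*

*Proof.* We may work in one $\mathcal D_P$. These groups $H^i$ are then finite over a noetherian $O$-algebra, by [He]. By Theorems 5.2.1 and 1.3.1(i), the reduction of the complex modulo $\varpi$ lies in degree $0$. So $\varpi$ is injective on $H^i$ for $i\neq1$. On $H^1$ it is surjective, hence also injective. ∎
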